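\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\ee}{\mathfrak{e}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Capture of solitons for the Zakharov system]{On the capture of colliding solitons for the one-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time outcome of a soliton collision for the one-dimensional Zakharov system. We prove that two equal solitons of small amplitude, which are in phase and approach each other slowly enough, never separate again. At all times after the collision, a fraction at least $(\sqrt5-1)/2$ of the total mass stays in one fixed compact interval. The result holds in the energy space and is stable under even perturbations. Our main tool is a monotonicity formula for the momentum whose error is integrable in time, although the nonlinearity is cubic and focusing. This formula holds for all solutions of small mass, without parity conditions, and also for the Zakharov-Rubenchik/Benney-Roskes system.
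\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The model}
This work concerns the long-time behavior of a Schr\"odinger field coupled to two sound waves,
\begin{equation}\label{S}
\begin{cases}
i\partial_t\psi+\partial_x^2\psi=(n_++n_-+\lambda|\psi|^2)\psi,\\
\partial_tn_\pm+c_\pm\partial_xn_\pm=-b_\pm\partial_x(|\psi|^2).
\end{cases}
\end{equation}
Here $t,x\in\R$, the function $\psi$ is complex-valued, $n_\pm$ are real-valued, and
\[
c_-<0<c_+,\qquad b_-<0<b_+,\qquad \lambda\in\R.
\]
We consider two instances of \eqref{S}. The first is the Zakharov-Rubenchik/Benney-Roskes (ZR/BR) system \cite{ZR,BR}, in the range of parameters of \cite{MP}. It takes the form \eqref{S} once its transport equations are diagonalized and $x$ is rescaled. The second is the Zakharov system for Langmuir waves \cite{Za}, which corresponds to $c_\pm=\pm1$, $b_\pm=\pm\frac12$ and $\lambda=0$. In terms of $n:=n_++n_-$ and $w:=n_+-n_-$, it reads
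\begin{equation}\label{Z}
i\partial_t\psi+\partial_x^2\psi=n\psi,\qquad \partial_tn+\partial_xw=0,\qquad \partial_tw+\partial_x(n+|\psi|^2)=0.
\end{equation}

We denote the densities of mass, current and momentum by
\[
\rho:=|\psi|^2,\qquad j:=2\im(\bar\psi\psi_x),\qquad p:=\frac j2+\sum_\pm\frac{n_\pm^2}{2b_\pm}.
\]
In the case of \eqref{Z} we have $p=\frac j2+nw$. The flow conserves $M:=\int\rho$, $P:=\int p$ and the energy
\[
E:=\int\Big(|\psi_x|^2+(n_++n_-)\rho+\frac\lambda2\rho^2+\sum_\pm\frac{c_\pm n_\pm^2}{2b_\pm}\Big)dx.
\]
Both systems are globally well-posed in the energy space $X:=H^1\times L^2\times L^2$, with persistence of regularity \cite{GTV,LM}. By the Gagliardo-Nirenberg inequality, the norm $\|\cdot\|:=\|\cdot\|_X$ of a solution is bounded in terms of $M$ and $E$, uniformly in time. All solutions below belong to $C(\R,X)$. For \eqref{Z} we write $u=(\psi,n,w)$, and we say that $u$ is \emph{even} if $\psi$ and $n$ are even and $w$ is odd. The flow preserves this property.

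\medskip

Given $\kappa>0$ and $|v|<1$, let
\[
Q(x):=\sqrt2\,\kappa\sech(\kappa x),\qquad R_v:=\big(\sqrt{1-v^2}\,e^{ivx/2}Q,\,-Q^2,\,-vQ^2\big).
\]
Then $e^{i(\kappa^2+v^2/4)t}R_v(x-vt)$ is a soliton of \eqref{Z}, where phase factors act on the first component only. These solitons are orbitally stable \cite{Oh,Wu}; see \cite{Ol} for the ZR/BR system. Rialland \cite{Ri} constructed solutions of \eqref{Z} that converge to any prescribed sum of solitons with distinct speeds, in one time direction. For general solutions, Mart\'inez \cite{Ma} and Mart\'inez and Palacios \cite{MP} used virial identities to prove decay in certain regions of space-time. None of these results says what remains after two solitons meet.

\medskip

Solitons of small amplitude are close to those of the cubic Schr\"odinger equation, which pass through each other unchanged \cite{ZS}. However, the numerical experiments of Degtyarev, Makhankov and Rudakov \cite{DMR} showed that two Langmuir solitons may radiate sound and merge. A similar capture at low speed is observed for the kinks of the $\phi^4$ model \cite{CSW}. The rigorous results on non-integrable collisions that we know of describe other outcomes. The solitons separate and leave a small defect \cite{MM1,Mu}, some radiation is emitted \cite{MM2}, a small soliton is split \cite{Pe}, or two bubbles annihilate \cite{JL}. We are not aware of a previous proof of capture.

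\subsection{Main results}
Two equal solitons in phase, placed at $\pm\ell$ and approaching each other with speed $v$, are described by the even state
\[
U_{v,\ell}(x):=R_{-v}(x-\ell)+R_v(x+\ell).
\]
Our first result states that they are captured if $v$ is small.

\begin{thm}\label{T1}
There exists $\kappa_0>0$ such that, for every $\kappa\in(0,\kappa_0]$, there are constants $v_0,A,R>0$ with the following property. Let $0<v\le v_0$ and $\ell_0\ge1/v$, and let $u$ be an even solution of \eqref{Z} such that
\[
\|u(0)-U_{v,\ell_0}\|\le v\,\ell_0^{-A}.
\]
Then there exists $T>0$ such that
\begin{equation}\label{capture}
\int_{-R}^R|\psi(t,x)|^2dx\ \ge\ \frac{\sqrt5-1}{2}\int_\R|\psi(t,x)|^2dx\qquad\text{for all }t\ge T.
\end{equation}
\end{thm}

\begin{rem}
Each incoming soliton carries one half of the mass. After the collision, more than $61\%$ of the mass stays in $[-R,R]$ forever, and less than $20\%$ lies on either side of this interval. Conservation laws alone cannot explain this, since the time-reversed data have the same mass, momentum and energy, and describe two solitons moving apart.
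\end{rem}

\begin{rem}
The initial distance can be arbitrarily large. In particular, \eqref{capture} holds for every even solution that comes from infinity as a pure two-soliton, in the sense that
\[
\|u(t)-e^{i(\kappa^2+v^2/4)t}U_{v,-vt}\|=o(|t|^{-A})\quad\text{as }t\to-\infty.
\]
The multi-solitons constructed in \cite{Ri} converge at an exponential rate.
\end{rem}

Theorem \ref{T1} follows from a more general statement, which is a one-pass theorem in the terminology of \cite{NS}. We measure the distance from $u$ to the set of widely separated pairs at rest by
\[
d(u):=\inf_{\theta\in\R,\ \ell>0}\big(\|u-e^{i\theta}U_{0,\ell}\|+e^{-\kappa\ell}\big).
\]

\begin{thm}\label{T2}
For every $\kappa\in(0,\kappa_0]$ there are $\alpha>\delta_0>0$ and $R>0$ with the following property. If $u$ is an even solution of \eqref{Z} such that $d(u(t_0))\le\delta_0$ and $d(u(T))\ge\alpha$ for some $t_0<T$, then \eqref{capture} holds.
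\end{thm}

\begin{rem}
We do not prove that the captured state converges to a single soliton, and the constants $v_0$, $\delta_0$ and $R$ are not explicit. Evenness is essential to our argument, because a pair can also lower its energy by transferring mass from one soliton to the other. For this reason Theorems \ref{T1} and \ref{T2} do not cover the ZR/BR system.
\end{rem}

The main difficulty is to show that what leaves the collision never comes back. The usual tool is the monotonicity of the momentum located to the right of a moving point \cite{MMT}. For a cubic focusing nonlinearity, small solitons may sit near that point, and they produce an error of order $1/t$, which is not integrable. Our last result removes this obstruction. Let $\chi$ be the function such that $\chi(-\infty)=0$, $\chi(+\infty)=1$ and $\chi'=\frac2\pi(1+x^2)^{-2}$. Given $\Gamma>0$ and $\nu,\tau\in\R$, we set $L(t):=(t+2\tau)^{1/2}$ and
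\begin{equation}\label{Psi}
\Psi_\nu(t):=\sup_{x_0\in\R}\bigg\{\int\chi\Big(\frac{x-x_0}{L(t)}\Big)\Big(p-\frac\nu2\rho\Big)dx+\frac\Gamma2\Big(\int\chi\Big(\frac{x-x_0}{L(t)}\Big)\rho\,dx\Big)^2\bigg\}.
\end{equation}

\begin{thm}\label{T3}
Consider the Zakharov or the ZR/BR system, and let $J\subset(c_-,c_+)$ be a compact interval. There exist $\Gamma\ge1$ and $M_0\in(0,\frac1{4\Gamma}]$ such that every solution with $M\le M_0$ satisfies
\[
\Psi_\nu(t_2)\ge\Psi_\nu(t_1)-\frac{C}{L(t_1)}\qquad\text{for all }\nu\in J,\ \tau\in\R\text{ and }t_2\ge t_1\ge1-2\tau.
\]
The constant $C$ depends on the solution only through a bound for $\sup_t\|u(t)\|$.
\end{thm}

\begin{rem}
Theorem \ref{T3} requires neither symmetry nor smallness of the energy. Because of the quadratic term in \eqref{Psi}, an optimal point $x_0$ can lie near a lump of mass only if there is enough kinetic energy nearby to dominate the focusing term.
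\end{rem}

The proof of Theorem \ref{T2} goes as follows. If \eqref{capture} fails at some late time, then a variational argument shows that the solution is almost at rest at that time. Theorem \ref{T3} carries this information backwards, and implies that the collision emitted no sound. On the other hand, slow solitons approach each other according to the law $\ell(t)\simeq\kappa^{-1}\log|t|$, and such a motion does emit sound.

Several of the ideas involved come from earlier work. Testing the transport equations along their characteristics is the method of \cite{MP}. The penalized supremum in \eqref{Psi} is inspired by Graf's construction in $N$-body scattering \cite{Gr,De}. The logarithmic regime was studied for Schr\"odinger equations in \cite{Ng}, and our corrected momentum is of the type used in \cite{JL,JKL}. The idea of detecting inelasticity through radiation emitted long before the collision appears in \cite{MM2}.

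\section{Preliminary lemmas}

Unless stated otherwise, implicit constants may depend on $\kappa$. Identities are computed for smooth solutions. They extend to $X$, in integrated form, by approximation.

\subsection{Virial identities}
Solutions of \eqref{S} satisfy
\begin{equation}\label{laws}
\rho_t+j_x=0,\qquad p_t+\sigma_x=0,
\end{equation}
where
\[
\sigma:=2|\psi_x|^2-\frac12\rho_{xx}+(n_++n_-)\rho+\frac\lambda2\rho^2+\sum_\pm\frac{c_\pm n_\pm^2}{2b_\pm}.
\]
Given a speed $\nu$, we set $D_\nu:=\partial_x-i\nu/2$ and $\ee_\nu:=|D_\nu\psi|^2+n_+^2+n_-^2$, and we define
\[
\St_\nu:=2|D_\nu\psi|^2+(n_++n_-)\rho+\frac\lambda2\rho^2+\sum_\pm\frac{(c_\pm-\nu)n_\pm^2}{2b_\pm}.
\]
The flux of $p-\frac\nu2\rho$ in the frame moving with speed $\nu$ is
\begin{equation}\label{flux}
\sigma-\frac\nu2j-\nu\Big(p-\frac\nu2\rho\Big)=\St_\nu-\frac12\rho_{xx}.
\end{equation}
For $\nu$ in a compact subset of $(c_-,c_+)$, we have the pointwise bounds
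\begin{equation}\label{pw}
c\,\ee_\nu-C\rho^2\le\St_\nu\le C(\ee_\nu+\rho^2),\qquad \Big|p-\frac\nu2\rho\Big|\le|\psi||D_\nu\psi|+C(n_+^2+n_-^2).
\end{equation}
Here $c,C>0$ depend only on that set and on the coefficients of the system.

\begin{lem}\label{Lvir}
Let $u$ solve \eqref{Z}, and put $s:=t+2\tau>0$ and $y:=x/s$. Let $f$ be a smooth function that vanishes near $-\infty$ and is such that $f''$ has compact support. Define
\[
G_f(t):=\int\Big(f'(y)\,p+\frac12\big(f(y)-yf'(y)\big)\rho\Big)dx.
\]
Then
\begin{equation}\label{vir1}
G_f'=\frac1s\int f''(y)\St_y\,dx-\frac1{2s^3}\int f''''(y)\rho\,dx.
\end{equation}
If $f$ is bounded, we also have
\begin{equation}\label{vir2}
\frac d{dt}\Big(s\int f(y)\rho\,dx\Big)=2G_f-2\int f'(y)\,nw\,dx.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{laws}, we have $sG_f'=\int f''(y)\big(\sigma-yp-\frac y2(j-y\rho)\big)$. Thus \eqref{vir1} follows from \eqref{flux}. The left-hand side of \eqref{vir2} equals $\int f\rho+\int f'(j-y\rho)$, and $j=2p-2nw$.
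\end{proof}

\subsection{Energy estimates}
From here until the end of Section \ref{sec4} we work with \eqref{Z}. A pair of solitons at rest, infinitely far apart, has mass $8\kappa$ and energy $-\frac83\kappa^3=-(8\kappa)^3/192$. The next lemma explains the constant in \eqref{capture}.

\begin{lem}\label{Lrest}
Let $u_k\in X$ be even, with $M(u_k)\to8\kappa$ and $E(u_k)\to-\frac83\kappa^3$. Assume that there are $R_k\to\infty$ such that $\int_{-R_k}^{R_k}\rho_k\le\frac{\sqrt5-1}2M(u_k)$. Then $\|p_k\|_{L^1}\to0$.
\end{lem}

\begin{proof}
The sequence is bounded in $X$. Omitting the index $k$, we write
\begin{equation}\label{Esplit}
E=\int\Big(|\psi|_x^2-\frac12|\psi|^4\Big)+\int_{\rho>0}\frac{j^2}{4\rho}+\frac12\int\big((n+\rho)^2+w^2\big).
\end{equation}
Choose $r\in[0,R_k]$ with $\rho(r)\le M/R_k$, and let $f:=(|\psi|-|\psi(r)|)_+$. Then $|f_x|\le\big||\psi|_x\big|$ and $\int f^4=\int|\psi|^4+o(1)$. Since $f(\pm r)=0$, we can apply the sharp Gagliardo-Nirenberg inequality
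\[
\int\Big(g_x^2-\frac12g^4\Big)\ge-\frac1{48}\|g\|_{L^2}^6
\]
to the restrictions of $f$ to the three intervals determined by $\pm r$. Write $\int_{-r}^r\rho=aM$. It follows that the first integral in \eqref{Esplit} is at least
\[
-\frac{M^3}{48}\Big(a^3+\frac{(1-a)^3}4\Big)-o(1).
\]
The function in parentheses is convex, and it equals $\frac14$ both at $a=0$ and at $a=\frac{\sqrt5-1}2$. Hence the first integral is at least $-M^3/192-o(1)$, and the other two tend to zero. By the Cauchy-Schwarz inequality, $j\to0$ and $nw\to0$ in $L^1$.
\end{proof}

Suppose now that $u$ is even and that $d(u)\le\alpha_0$, with $\alpha_0$ small. Write $Q_\pm:=Q(x\mp\ell)$ and $q:=e^{-\kappa\ell}$. By the implicit function theorem, there are parameters $\theta$ and $\ell$ such that
\[
\ve=(z,m,w):=e^{-i\theta}u-U_{0,\ell},\qquad z=z_1+iz_2,
\]
satisfies
\begin{equation}\label{orth}
\langle z_1,(x-\ell)Q_+\rangle=\langle z_2,Q_+\rangle=0,\qquad \|\ve\|+q\approx d(u).
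\end{equation}
Along a solution, $\theta$ and $\ell$ are $C^1$ functions of time.

We shall also compare $u$ with a moving pair, using the same parameters. Fix $\eta\in(0,\frac12)$ and a smooth odd function $\omega$ with $|\omega|\le1$ and $\omega=1$ on $[\eta,\infty)$. For $v\ge0$ we define
\[
\ve_v:=e^{-i\theta}u-U_{v,\ell},\qquad \FF_v(u):=E+\Big(\kappa^2+\frac{v^2}4\Big)M+v\int\omega\Big(\frac x\ell\Big)p\,dx-F_v.
\]
Here $F_v$ is twice the value of $E+(\kappa^2+\frac{v^2}4)M-vP$ at $R_v$. Finally, let $\Delta_v:=M(u)-2M(R_v)$, and set $e_0:=q^2$ and $e_v:=q^{2-2\eta}$ for $v>0$.

\begin{lem}\label{Lcoer}
If $\alpha_0$ and $v\ge0$ are small enough, then
\[
|\FF_v(u)|\le C(\|\ve_v\|^2+e_v),\qquad c\|\ve_v\|^2\le\FF_v(u)+C(\Delta_v^2+e_v).
\]
For $v>0$, the constant $C$ depends on $\eta$.
\end{lem}

\begin{proof}
We expand $\FF_v$ at $U_{v,\ell}$, keeping $\ell$ fixed. The state $R_{\pm v}$ is a critical point of $E+(\kappa^2+\frac{v^2}4)M\mp vP$. The overlap of the two solitons is $O(\ell q^2)$. The right soliton is $O(q^{1-\eta})$ where $\omega(x/\ell)\ne1$, and symmetrically for the left one. Therefore, at $U_{v,\ell}$, the functional is $O(e_v)$ and its differential is $O(e_v^{1/2})$. When $v=0$ there is no cutoff, and no factor $\ell$ is lost, because
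\[
\langle Q_+',Q_-'\rangle+\kappa^2\langle Q_+,Q_-\rangle=\langle Q_+^3,Q_-\rangle=O(q^2).
\]
In this proof we write $\ve_v=(z,m,w)$. We obtain
\[
\FF_v(u)=H(\ve_v)+O\big(e_v+e_v^{1/2}\|\ve_v\|\big)+O\big(v\|\ve_v\|^2+\|\ve_v\|^3\big),
\]
where
\[
H:=\int\Big(|z_x|^2+(\kappa^2-Q_+^2-Q_-^2)|z|^2+2(Q_++Q_-)z_1m+\frac{m^2+w^2}2\Big).
\]
This proves the first bound.

For a single soliton, the corresponding quadratic form is
\[
\langle L_+z_1,z_1\rangle+\langle L_-z_2,z_2\rangle+\tfrac12\|m+2Qz_1\|_{L^2}^2+\tfrac12\|w\|_{L^2}^2,
\]
with $L_+=-\partial_x^2+\kappa^2-3Q^2$ and $L_-=-\partial_x^2+\kappa^2-Q^2$. By \cite{We}, $L_+$ is coercive in $H^1$ on $\{Q,xQ\}^\perp$, and $L_-$ is coercive on $\{Q\}^\perp$. Using a partition of unity at scale $\ell$, and evenness, we get for large $\ell$
\[
H\ge c\|\ve_v\|^2-C\big(\langle z_1,(x-\ell)Q_+\rangle^2+\langle z_2,Q_+\rangle^2+\langle z_1,Q_+\rangle^2\big).
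\]
The first component of $R_{-v}-R_0$ has even real part and odd imaginary part. Hence \eqref{orth} shows that the first two scalar products are $O(\ell^2q^2)$. Expanding the mass and using evenness, we see that the third one is $O(|\Delta_v|+v\|\ve_v\|+\|\ve_v\|^2+\ell q^2)$. The second bound follows.
\end{proof}

Since $\FF_0$ and $\Delta_0$ are conserved, the case $v=0$ has the following consequence. If an even solution satisfies $d(u(t_0))\le\delta$ at some time $t_0$, then
\begin{equation}\label{dq}
d(u(t))\lesssim q(t)+\delta\qquad\text{whenever }d(u(t))\le\alpha_0.
\end{equation}

\subsection{Motion of the solitons}
We abbreviate $d=d(u(t))$, and we set $M_*:=2\kappa+\int Q^4$.

\begin{lem}\label{Lmod}
For every $\varpi>0$ there is $\alpha>0$ with the following property. If $u$ is an even solution and $d\le\alpha$ on a time interval, then there are $C^1$ functions $\xi$ and $\PP$ on that interval such that
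\begin{gather}
|\xi-\ell|\le\varpi,\qquad|\ell'|+|\PP|\lesssim d,\qquad|M_*\xi'-\PP|\le\varpi d,\label{m1}\\
|\PP'+32\kappa^4q^2|\lesssim d^2/\ell,\label{m2}\\
|\PP+M_*v|\lesssim\|\ve_v\|+v^2+d^2\qquad\text{for }0\le v\le\tfrac12.\label{m3}
\end{gather}
The implicit constants do not depend on $\varpi$.
\end{lem}

\begin{proof}
\emph{Step 1: the parameters.} With $\vartheta:=\theta'-\kappa^2$, the equation for $z$ is
\[
iz_t+z_{xx}-\kappa^2z+(Q_+^2+Q_-^2)z=(m+\vartheta)(Q_++Q_-+z)+i\ell'(Q_+'-Q_-')-Q_+^2Q_--Q_-^2Q_+.
\]
We differentiate the orthogonality conditions in \eqref{orth}. Using $L_-(xQ)=-2Q'$ and $\langle Q',xQ\rangle=-2\kappa$, we get
\begin{equation}\label{par}
|\ell'|+|\vartheta|\lesssim d,\qquad 2\kappa\ell'=-2\langle z_2,Q_+'\rangle+O(d^2).
\end{equation}

\emph{Step 2: the momentum.} We subtract the left soliton, and set
\[
\tilde\psi:=Q_++z,\qquad \tilde n:=-Q_+^2+m.
\]
These functions solve
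\begin{gather*}
i\tilde\psi_t+\tilde\psi_{xx}-\theta'\tilde\psi-\tilde n\tilde\psi=f:=\tilde nQ_--Q_-^2\tilde\psi+\vartheta Q_--i\ell'Q_-',\\
\tilde n_t+w_x=\ell'(Q_-^2)',\qquad w_t+(\tilde n+|\tilde\psi|^2)_x=-2(Q_-\re\tilde\psi)_x.
\end{gather*}
Let $\tilde p$ and $\tilde\sigma$ be the densities $p$ and $\sigma$ computed for $(\tilde\psi,\tilde n,w)$. Let $\zeta$ be a fixed smooth function of $x/\ell$, equal to $0$ for $x\le-\ell/2$ and to $1$ for $x\ge-\ell/4$. We define $\PP:=\int\zeta\tilde p$. Expanding in $\ve$, we find
\begin{equation}\label{Plin}
\PP=-2\langle z_2,Q_+'\rangle-\langle w,Q_+^2\rangle+O(d^2).
\end{equation}
This gives $|\PP|\lesssim d$. Inserting $\ve=\ve_v+U_{v,\ell}-U_{0,\ell}$ in \eqref{Plin}, we also get \eqref{m3}.

When we compute $\PP'$, the two source terms containing $\tilde nQ_-\re\tilde\psi_x$ cancel. What remains is
\begin{align*}
\PP'={}&\int\big(\zeta_x\tilde\sigma+\zeta_t\tilde p+\zeta_x\re(\bar f\tilde\psi)\big)\\
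&+\int\zeta\Big(-2\tilde nQ_-'\re\tilde\psi-Q_-^2\partial_x|\tilde\psi|^2+2\vartheta Q_-\re\tilde\psi_x-2\ell'Q_-'\im\tilde\psi_x+\ell'(Q_-^2)'w\Big).
\end{align*}
On the support of $\zeta_x$, the functions $Q_+$ and $Q_+'$ are $O(q^{5/4})$ in $L^2\cap L^\infty$. Hence the first line is $O(d^2/\ell)$. On the support of $\zeta$, the functions $Q_-$ and $Q_-'$ are $O(q^{1/2})$ in $L^2\cap L^\infty$. Moreover, $Q_+Q_-=O(\ell q^2)$ in $L^1\cap L^\infty$. Thus the second line equals
\[
2\int\zeta Q_+^3Q_-'+O(q^{1/2}d^2+\ell q^2d).
\]
Finally, $Q'(x)=-2\sqrt2\kappa^2e^{-\kappa x}+O(e^{-3\kappa x})$ for $x>0$, and $\int Q^3e^{-\kappa x}=4\sqrt2\kappa^2$. Therefore $2\int\zeta Q_+^3Q_-'=-32\kappa^4q^2+O(q^3)$, and \eqref{m2} follows.

\emph{Step 3: the position.} Let $\Lambda\ge1$, and let $\phi$ be the product of $2\kappa\tanh(\kappa x)$ and a smooth cutoff to $|x|\lesssim\Lambda$. Then
\[
\|\phi\|_{L^2}\lesssim\Lambda^{1/2},\qquad\|\phi'-Q^2\|_{L^2}\lesssim\Lambda^{-1/2}.
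\]
Since $m_t=-w_x-\ell'(Q_+^2)'+\ell'(Q_-^2)'$, we have
\[
\frac d{dt}\int\phi(x-\ell)\,m\,dx=\langle w,Q_+^2\rangle+\ell'\int Q^4+O(\Lambda^{-1/2}d)+O_\Lambda(d^2).
\]
Define $\xi:=\ell-M_*^{-1}\int\phi(x-\ell)m$. By \eqref{par} and \eqref{Plin},
\[
M_*\xi'-\PP=O(\Lambda^{-1/2}d)+O_\Lambda(d^2),\qquad \xi-\ell=O(\Lambda^{1/2}d).
\]
To obtain \eqref{m1}, we choose first $\Lambda$ large and then $\alpha$ small.
\end{proof}

It is convenient to measure the separation by $r:=e^{\kappa\xi}$, which is comparable to $1/q$.

\begin{lem}\label{Lric}
If $\varpi$ and $\alpha$ are small enough, the following holds. Let $u$ be an even solution such that $d(u(t_0))\le\delta$ for some $t_0$. Assume that $d\le\alpha$ on an interval $I$ with left endpoint $t_2$, and that $r(t_2)=1/\delta$ and $r'(t_2)\le0$. Then there is $t_3\ge t_2$, with $t_3-t_2\lesssim1/\delta$, such that
\[
r\approx1/\delta\ \text{ on }I\cap[t_2,t_3],\qquad -r'\approx1\ \text{ on }I\cap(t_3,\infty).
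\]
Moreover, $d\approx1/r$ on $I$.
\end{lem}

\begin{proof}
As long as $r\le2/\delta$, estimate \eqref{dq} gives $d\approx q$. Let $\beta:=r\PP$. We may assume that $1/\ell\le\varpi$. Then Lemma \ref{Lmod} yields
\[
|\beta|\lesssim1,\qquad r'=\frac{\kappa\beta}{M_*}+O(\varpi),\qquad r\beta'=\frac{\kappa\beta^2}{M_*}-32\kappa^4+O(\varpi).
\]
In particular, $\beta(t_2)\le C\varpi$. Define $\beta_0>0$ by $\kappa\beta_0^2=8\kappa^4M_*$. If $\varpi$ is small, then $r\beta'\le-16\kappa^4$ whenever $|\beta|\le\beta_0$. Hence $\beta$ decreases until it enters $(-\infty,-\beta_0]$, and it never leaves this set. During the first stage we have $\int dt/r\lesssim1$ and $-C\le r'\le C\varpi$. Thus $r$ decreases at most by a bounded factor, and it stays below $2/\delta$. During the second stage we have $-r'\approx1$.
\end{proof}

We now fix $\varpi$ and $\alpha$, depending only on $\kappa$. We take them so small that Lemma \ref{Lric} and estimate \eqref{speed} below hold, and that every state with $d\le\alpha$ has at least three quarters of its mass in $\{|x|\le2\ell\}$. This is the number $\alpha$ of Theorem \ref{T2}.

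\section{Proof of Theorem \ref{T1}}

In this section we deduce Theorem \ref{T1} from Theorem \ref{T2}. If $v_0$ is small, then $d(u(0))\le\delta:=C_1v\le\delta_0$, where $C_1$ depends only on $\kappa$. It is therefore enough to show that the solitons do collide, that is, that $d(u(T))\ge\alpha$ for some $T>0$. Assume on the contrary that $d<\alpha$ for all $t\ge0$. In this section $o(\cdot)$ refers to the limit $v\to0$.

By the parity argument in the proof of Lemma \ref{Lcoer}, the conditions \eqref{orth} hold at $(\theta,\ell)=(0,\ell_0)$ up to an error $O(v\ell_0^{-A}+\ell_0^2e^{-2\kappa\ell_0})$. Hence $\ell(0)=\ell_0+o(1)$, and
\begin{equation}\label{init}
\|\ve_v(0)\|+|\Delta_v|\lesssim v\ell_0^{-A}+q(0).
\end{equation}
We shall take $A\ge1$, so that $\PP(0)=-M_*v+o(v)$ by \eqref{m3}. Let $[0,T_1)$ be the maximal interval on which $\PP<-M_*v/2$ and $r>1/\delta$. On this interval $d\lesssim v$, by \eqref{dq}. Since $\varpi$ is small, \eqref{m1} gives
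\begin{equation}\label{speed}
-Cv\le\xi'\le-v/4.
\end{equation}
In particular, $T_1$ is finite. We claim that $\PP(T_1)<-M_*v/2$. To prove this, we distinguish two regions.

\subsection{The region $\kappa\xi\ge(1+3\eta)\log(1/v)$}
The derivatives of $\omega(x/\ell)$ are supported in $\{|x|\le\eta\ell\}$, where $U_{v,\ell}$ is $O(q^{1-\eta})$ in $H^1$. Thus \eqref{laws} gives
\[
\Big|\frac d{dt}\FF_v(u)\Big|\le C_\eta\,\frac v\ell\,\big(\|\ve_v\|^2+q^{2-2\eta}\big).
\]
By \eqref{speed}, we can regard $Z:=\|\ve_v\|^2$ as a function of $\xi$. Lemma \ref{Lcoer} and \eqref{init} then yield
\[
Z(\xi)\le C_2\Big(v^2\ell_0^{-2A}+e^{-\kappa(2-2\eta)\xi}+\int_\xi^{\xi(0)}Z(\xi_1)\frac{d\xi_1}{\xi_1}\Big),
\]
where $C_2$ depends only on $\kappa$ and $\eta$. By Gr\"onwall's inequality,
\[
Z(\xi)\le C_\eta\big(v^2\ell_0^{C_2-2A}+e^{-\kappa(2-2\eta)\xi}\big).
\]
We choose $A:=1+C_2/2$. Since $(1+3\eta)(1-\eta)>1$, we get $\|\ve_v\|=o(v)$ in this region. Hence $\PP=-M_*v+o(v)$, by \eqref{m3}.

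\subsection{The remaining region}
Here $\log(1/\delta)\le\kappa\xi\le(1+3\eta)\log(1/v)$. By \eqref{speed}, the time spent in this region is $O\big((1+\eta\log(1/v))/v\big)$. By \eqref{m2}, we have $\PP'\le Cv^2/\log(1/v)$. Therefore $\PP$ increases at most by $C\eta v+o(v)$, with $C$ independent of $\eta$. The claim follows if we choose first $\eta$ and then $v_0$ small enough.

\medskip

Consequently $r(T_1)=1/\delta$ and $r'(T_1)<0$. Lemma \ref{Lric}, applied on $I=[T_1,\infty)$, shows that $r$ becomes negative in finite time. This is absurd, and the proof is complete. \qed

\section{Proof of Theorem \ref{T2}}\label{sec4}

We take $\Gamma$ and $M_0$ from Theorem \ref{T3}, which is proved in Section \ref{sec5}, with $J=[\frac14,\frac12]$. We require that $9\kappa_0\le M_0$. One more smallness condition on $\kappa_0$ will appear in the proof of Proposition \ref{Pdecay}.

\subsection{Reduction to a sequence of solutions}
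Suppose that the theorem is false. Then there are $\delta_k\to0$, $R_k\to\infty$ and even solutions $u_k$ with the following properties. Each $u_k$ satisfies $d\le\delta_k$ at some time, and it later reaches $d=\alpha$. After a translation in time, this happens for the first time at $t=0$. Finally, at some time $T_k\ge0$ we have
\[
\int_{-R_k}^{R_k}\rho_k(T_k)\,dx<\frac{\sqrt5-1}2M(u_k).
\]
Note that $M(u_k)\to8\kappa$ and $E(u_k)\to-\frac83\kappa^3$. In particular, the solutions $u_k$ are uniformly bounded in $X$.

By \eqref{dq}, the numbers $\ell_k(0)$ are bounded. So three quarters of the mass of $u_k(0)$ lie in a fixed interval. By \eqref{laws}, the mass weighted by a smooth cutoff at scale $R_k$ varies at a rate $O(1/R_k)$. This forces $T_k\to\infty$. Together with Lemma \ref{Lrest}, we have
\begin{equation}\label{rest}
T_k\to\infty,\qquad\|p_k(T_k)\|_{L^1}\to0.
\end{equation}

Next, we apply Lemma \ref{Lric} with $\delta=\delta_k^{1/2}$, taking for $t_2$ the last negative time at which $r_k=1/\delta$. Since $r_k(0)\approx1$, there are times $t_k\to-\infty$ such that $r_k(t)\approx1+|t|$ on $[t_k,0]$. In other words,
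\begin{equation}\label{past}
\|\ve_k(t)\|\lesssim\frac1{1+|t|},\qquad\ell_k(t)=\frac1\kappa\log(1+|t|)+O(1)\qquad\text{for }t\in[t_k,0].
\end{equation}
The derivatives $\ell_k'$ are bounded. After extracting a subsequence, $\ell_k$ converges locally uniformly on $(-\infty,0]$ to a function $\ell_\infty$, which obeys the same estimate. We shall prove that \eqref{rest} and \eqref{past} are incompatible.

\subsection{Decay in far field regions}
As in Lemma \ref{Lvir}, we write $s=t+2\tau$ and $y=x/s$. We begin with an estimate for a single solution.

\begin{lem}\label{Lcone}
Let $u$ solve \eqref{Z}, with $M\le1$. Let $T\ge\tau\ge1$ and $\frac14\le\nu<\nu'\le\frac12$. Put $h:=\nu'-\nu$, and let $K$ be the middle half of $[\nu,\nu']$. Define $\mu_\nu(t):=\int_{y\ge\nu}\rho\,dx$ and
\[
\mathcal E:=\int_{-\tau}^T\mu_\nu(t)^3\,\frac{dt}s+\frac1{\tau^2}+\int_{x\ge\tau/4}(|p|+\rho)(-\tau)\,dx+\sup_{\nu_0\in J}\Psi_{\nu_0}(T)+\frac{1+\|p(T)\|_{L^1}}{T^{1/2}}.
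\]
Then, with an absolute constant $C_0$,
\[
\sup_{-\tau\le t\le T}\mu_{\nu'}(t)+\int_{-\tau}^T\int_{y\in K}(n^2+w^2)\,dx\,\frac{dt}s\le C_0h^{-4}\mathcal E.
\]
\end{lem}

\begin{proof}
All constants in this proof are absolute. Take $\varphi\in C_c^\infty((\nu,\nu'))$ with $0\le\varphi\le1$, $\varphi=1$ on $K$ and $|\varphi^{(i)}|\lesssim h^{-i}$. Let $a$ be the function that vanishes for $y\le\nu$ and satisfies $a''=\varphi^2$. Then
\[
G_a(t)=\int a''(\nu_0)\int_{x>\nu_0s}\Big(p-\frac{\nu_0}2\rho\Big)dx\,d\nu_0.
\]
We replace the sharp cutoff by $\chi((x-\nu_0s)/L)$. Since $\chi-1_{(0,\infty)}$ is integrable, this changes the expression by $O(L/s)\,(\|p\|_{L^1}+M)$. It follows that $G_a(T)\lesssim\mathcal E$. Clearly we also have $|G_a(-\tau)|\lesssim\mathcal E$.

From $\rho_x=2\re(\bar\psi D_y\psi)$ we get
\[
\|\varphi\psi\|_{L^\infty}^2\lesssim\mu_\nu^{1/2}\|\varphi D_y\psi\|_{L^2}+\frac{\mu_\nu}{hs}.
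\]
Hence, for every $\epsilon>0$,
\[
\int\varphi^2\rho^2\le\mu_\nu\|\varphi\psi\|_{L^\infty}^2\le\epsilon\int\varphi^2\ee_y+C_\epsilon\Big(\mu_\nu^3+\frac1{h^2s^2}\Big).
\]
Integrating \eqref{vir1} with $f=a$, and using \eqref{pw}, we obtain
\[
\mathcal D:=\int_{-\tau}^T\int\varphi^2(\ee_y+\rho^2)\,dx\,\frac{dt}s\lesssim h^{-2}\mathcal E.
\]
This gives the bound for $n^2+w^2$.

Now let $g$ increase smoothly from $0$ to $1$ across $K$, with $|g^{(i)}|\lesssim h^{-i}$. By \eqref{vir1} and \eqref{pw},
\[
\sup_{[-\tau,T]}|G_g|\lesssim h^{-1}\mathcal E+h^{-2}\mathcal D+h^{-4}\tau^{-2}\lesssim h^{-4}\mathcal E.
\]
We integrate \eqref{vir2} with $f=g$ from $-\tau$ to $t$, and divide by $s$. This gives
\[
\mu_{\nu'}(t)\le\int g\rho\,dx\lesssim\mathcal E+\sup|G_g|+h^{-1}\mathcal D\lesssim h^{-4}\mathcal E.\qedhere
\]
\end{proof}

We apply this lemma to the sequence $u_k$. Let
\[
\bar\mu(t,x_0):=\limsup_{k\to\infty}\int_{x\ge x_0}\rho_k(t,x)\,dx.
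\]

\begin{prop}\label{Pdecay}
If $\kappa_0$ is small enough, then for all $\tau\ge1$ and $t\ge-\tau$,
\begin{equation}\label{dec1}
\bar\mu\big(t,\tfrac25(t+2\tau)\big)\lesssim(t+2\tau)^{-2}.
\end{equation}
Moreover,
\begin{equation}\label{dec2}
\limsup_{k\to\infty}\ \frac1\tau\int_{-\tau}^{2\tau}\int_{\frac{17}{40}\le y\le\frac{19}{40}}(n_k^2+w_k^2)\,dx\,dt\lesssim\tau^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Since $\Gamma M_0\le\frac14$, definition \eqref{Psi} shows that $\Psi_{\nu_0}\le\|p\|_{L^1}$ for all $\nu_0\in J$. Fix $\tau$ and $T$, and apply Theorem \ref{T3} between the times $T$ and $T_k$. By \eqref{rest}, the functionals associated with $u_k$ satisfy
\[
\limsup_{k\to\infty}\ \sup_{\nu_0\in J}\Psi_{\nu_0}(T)\lesssim T^{-1/2}.
\]
By \eqref{past}, the integral at time $-\tau$ in $\mathcal E$ is $O(\tau^{-2})$ for large $k$. Thus Lemma \ref{Lcone} and Fatou's lemma give, for $-\tau\le t\le T$,
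\begin{equation}\label{iter}
\bar\mu(t,\nu's)\le C_0h^{-4}\Big(\int_{-\tau}^T\bar\mu\big(t',\nu(t'+2\tau)\big)^3\frac{dt'}{t'+2\tau}+C\tau^{-2}+CT^{-1/2}\Big).
\end{equation}

We say that property $D(\nu,a)$ holds if $\bar\mu(t,\nu s)\lesssim s^{-a}$ for all $\tau\ge1$ and $t\ge-\tau$. We shall use the following observation, where $\Lambda\ge1$ is fixed:
\begin{equation}\label{conv}
\sup_{-\tau\le t\le\Lambda\tau}\bar\mu(t,\nu s)\lesssim\tau^{-a}\ \text{ for all }\tau\ge1\quad\Longrightarrow\quad D\big((1+\tfrac2\Lambda)\nu,a\big).
\end{equation}
Indeed, for $t\ge\Lambda\tau$ it suffices to use the assumption with $t/\Lambda$ in place of $\tau$.

\emph{Step 1: a first rate.} Take $T=10\tau$. Let $\nu_i:=\frac5{16}-\frac1{16}2^{-i}$ and $\mu_i:=\sup_{[-\tau,T]}\bar\mu(t,\nu_is)$. By \eqref{iter}, there is an absolute constant $C_3$ such that
\[
\mu_{i+1}\le C_316^i\big(\mu_i^3+C\tau^{-1/2}\big),\qquad\mu_0\le8\kappa.
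\]
We require that $C_3(8\kappa_0)^2\le\frac18$. Then induction gives $\mu_i\le8\kappa\,4^{-i}$ as long as $C_3C\,64^i\tau^{-1/2}\le\kappa$. Taking the largest such $i$, we find $\bar\mu(t,\frac5{16}s)\lesssim\tau^{-1/6}$ on $[-\tau,10\tau]$. By \eqref{conv}, property $D(\frac38,\frac16)$ holds.

\emph{Step 2: improving the rate.} Assume $D(\nu,a)$, and let $T\to\infty$ in \eqref{iter}. For any $\nu'\in(\nu,\frac12]$ we get
\[
\bar\mu(t,\nu's)\lesssim\tau^{-3a}+\tau^{-2}\qquad\text{for all }t\ge-\tau.
\]
By \eqref{conv} with $\Lambda$ large, $D(\nu'',\min(3a,2))$ holds for every $\nu''>\nu$. Three applications of this step lead from $D(\frac38,\frac16)$ to $D(\frac25,2)$, which is \eqref{dec1}.

Finally, \eqref{dec2} follows from Lemma \ref{Lcone} with $\nu=\frac25$, $\nu'=\frac12$ and $T=\tau^4+2\tau$, together with \eqref{dec1} and the bounds used for \eqref{iter}.
\end{proof}

\subsection{The sound emitted before the collision}
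Let $f\in C_c^\infty((0,\infty))$ be supported in $[a_1,a_2]$, and let $Y$ be large. Implicit constants may now depend on $f$. Since $(\partial_t+\partial_x)(n+w)=-\rho_x$, the function
\[
I_k(t):=\int f\Big(\frac{x-t}Y\Big)(n_k+w_k)\,dx
\]
satisfies
\[
I_k'(t)=\frac1Y\int f'\Big(\frac{x-t}Y\Big)\rho_k\,dx.
\]
Set $\tau:=Y^3$ and $\tau_1:=a_1Y/2$. We estimate the variation of $I_k$ over $[-\tau,-\tau_1]$ in two ways.

\medskip

\emph{First estimate.} At time $-\tau$, the support of the test function lies in $\{x\le-\tau/2\}$. Hence \eqref{past} gives $|I_k(-\tau)|\lesssim Y^{1/2}/\tau=Y^{-5/2}$ for large $k$.

For $t\in[\frac32\tau,\frac{17}{10}\tau]$, the support lies in the region $\frac{17}{40}\le\frac x{t+2\tau}\le\frac{19}{40}$. By \eqref{dec2}, for large $k$ there is a time $t$ in this interval at which $|I_k(t)|\lesssim Y^{-5/2}$.

For $t\ge-\tau_1$, the support lies in $\{x\ge t+2\tau_1\}$. Applying \eqref{dec1} with $\tau_1$ in place of $\tau$, we get
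\[
\limsup_{k\to\infty}\int_{-\tau_1}^{2\tau}|I_k'(t)|\,dt\lesssim\frac1Y\int_{-\tau_1}^\infty\frac{dt}{(t+2\tau_1)^2}\lesssim Y^{-2}.
\]
These three bounds show that
\begin{equation}\label{silent}
\limsup_{k\to\infty}|I_k(-\tau_1)-I_k(-\tau)|\lesssim Y^{-2}.
\end{equation}

\medskip

\emph{Second estimate.} Since $\rho_k$ is even, we can write
\[
YI_k'(t)=M(u_k)\,f'(-t/Y)+\int W(t,x)\rho_k\,dx,
\]
where
\[
W(t,x):=\frac12f'\Big(\frac{x-t}Y\Big)+\frac12f'\Big(\frac{-x-t}Y\Big)-f'\Big(\frac{-t}Y\Big).
\]
The first term has zero integral over $[-\tau,-\tau_1]$. The kernel $W$ satisfies
\[
|W|\lesssim\min\Big(1,\frac{x^2}{Y^2}\Big),\qquad W=\frac{x^2}{2Y^2}f'''(-t/Y)+O\Big(\frac{x^4}{Y^4}\Big).
\]
If $-\tau\le t\le-2a_2Y$, then $W$ vanishes for $|x|\le|t|/2$. In this case \eqref{past} gives $\int|W|\rho_k\lesssim t^{-2}$.

If $-2a_2Y\le t\le-\tau_1$, we expand
\[
\rho_k=Q_+^2+Q_-^2+2Q_+Q_-+2(Q_++Q_-)z_1+|z|^2.
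\]
By \eqref{past}, we have $q+\|\ve_k\|\lesssim1/Y$ and $\ell_k\lesssim\log Y$. The third and fourth terms contribute $O(Y^{-3}\log^2Y)$ to $\int W\rho_k$, and the last one contributes $O(Y^{-2})$. Since $\int Q^2=4\kappa$, we obtain
\[
\int W\rho_k\,dx=\frac{4\kappa}{Y^2}f'''(-t/Y)\,\ell_k(t)^2+O(Y^{-2}).
\]
We integrate in time, let $k\to\infty$, and compare with \eqref{silent}. The result is
\begin{equation}\label{quad}
\Big|\int_0^\infty f'''(\varsigma)\,\ell_\infty(-Y\varsigma)^2\,d\varsigma\Big|\lesssim1\qquad\text{as }Y\to\infty.
\end{equation}

\subsection{End of the proof}
Let $g_Y(\varsigma):=\kappa\ell_\infty(-Y\varsigma)-\log Y$. By \eqref{past}, there is a constant $C$ such that $|g_Y(\varsigma)-\log\varsigma|\le C$ for all $\varsigma\ge1/Y$. Since $\int f'''=0$, estimate \eqref{quad} becomes
\[
2\log Y\int f'''g_Y+\int f'''g_Y^2=O(1).
\]
Therefore $\int f'''g_Y\to0$ for every $f\in C_c^\infty((0,\infty))$. Let $g$ be a weak-$*$ limit point of $g_Y$ in $L^\infty_{\rm loc}((0,\infty))$ as $Y\to\infty$. Then $g'''=0$, so $g$ is a polynomial. On the other hand, $|g(\varsigma)-\log\varsigma|\le C$ on $(0,\infty)$. This contradiction proves Theorem \ref{T2}. \qed

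\section{Proof of Theorem \ref{T3}}\label{sec5}

In this section we return to the general system \eqref{S}. Fix a compact interval $J'\subset(c_-,c_+)$ that contains $J$ in its interior. Implicit constants depend only on $J'$ and on the coefficients. We denote by $C_u$ any constant that may also depend on a bound for $\sup_t\|u(t)\|$. We shall choose first $\Gamma$ large, and then $M_0$ so that $\Gamma M_0$ is small.

Let $\nu_0\in J$, and let $F(t,x_0)$ be the expression in braces in the definition \eqref{Psi} of $\Psi:=\Psi_{\nu_0}$. By \eqref{laws}, $F$ is of class $C^1$, and $\partial_tF$ is bounded on $\{L\ge1\}$. Hence $\Psi$ is Lipschitz. The limits of $F$ as $x_0\to\pm\infty$ are $0$ and $P-\frac{\nu_0}2M+\frac\Gamma2M^2$, and they do not depend on time. Almost everywhere on the set where $\Psi$ equals the larger of these two numbers, we have $\Psi'=0$. At any other time the supremum is attained at some point $x_0$, and $\Psi'(t)=\partial_tF(t,x_0)$ if $\Psi$ is differentiable at $t$. Since $\int_{t_1}^\infty L^{-3}dt=2/L(t_1)$, it is enough to prove that
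\begin{equation}\label{goal}
\partial_tF(t,x_0)\ge-C_uL^{-3}\qquad\text{at every maximum point }x_0\text{ of }F(t,\cdot).
\end{equation}
We fix such a point, and we set
\[
\tilde x:=\frac{x-x_0}L,\qquad\nu:=\nu_0-2\Gamma\int\chi(\tilde x)\rho\,dx.
\]
Since $\Gamma M_0$ is small, we have $\nu\in J'$.

\subsection{Control of the focusing term}
Given $h\in\R$, let $\chi_h:=|\chi(\tilde x+h)-\chi(\tilde x)|$ and $m_h:=\int\chi_h\rho$. The function $\chi$ is monotone, so
\[
0\ge F(t,x_0-hL)-F(t,x_0)=\operatorname{sgn}(h)\int\chi_h\Big(p-\frac\nu2\rho\Big)+\frac\Gamma2m_h^2.
\]
By \eqref{pw} and the Cauchy-Schwarz inequality,
\[
\frac\Gamma2m_h^2\le m_h^{1/2}\Big(\int\chi_h\ee_\nu\Big)^{1/2}+C\int\chi_h\ee_\nu.
\]
One of the two terms on the right is at least $\Gamma m_h^2/4$. Since $\Gamma m_h\le\Gamma M_0$ is small, in both cases we obtain
\begin{equation}\label{key}
m_h^3\le\frac{16}{\Gamma^2}\int\chi_h\ee_\nu.
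\end{equation}

For $h\ge1$, let $I_h:=\{x:|\tilde x|\le h\}$ and $\mu:=\int_{I_h}\rho$. Since $\rho_x=2\re(\bar\psi D_\nu\psi)$ and $|I_h|\ge L$,
\[
\sup_{I_h}\rho\le\frac\mu L+2\mu^{1/2}\|D_\nu\psi\|_{L^2(I_h)}.
\]
Therefore, for every $\epsilon\in(0,1)$,
\[
\int_{I_h}\rho^2\le\epsilon\int_{I_h}\ee_\nu+\frac2\epsilon\mu^3+\frac\mu{L^2}.
\]
On $I_h$ we have $\chi_h+\chi_{-h}\ge\chi(1)-\chi(0)$, and hence $\mu\lesssim m_h+m_{-h}$. Using \eqref{key}, we arrive at
\begin{equation}\label{Ih}
\int_{I_h}\rho^2\lesssim\Big(\epsilon+\frac1{\epsilon\Gamma^2}\Big)\int(\chi_h+\chi_{-h})\ee_\nu+\frac1{L^2}.
\end{equation}
We integrate \eqref{Ih} against $h^{-5}dh$ over $[1,\infty)$. Notice that
\[
\int_1^\infty1_{I_h}\frac{dh}{h^5}\approx\chi'(\tilde x),\qquad\int_1^\infty(\chi_h+\chi_{-h})\frac{dh}{h^5}\lesssim\chi'(\tilde x).
\]
The second bound holds because $\chi_{\pm h}\lesssim h\chi'(\tilde x)$ for $h\le|\tilde x|/2$, and $\chi_{\pm h}\le1$ for all $h$. Choosing $\epsilon=1/\Gamma$, we conclude that
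\[
\int\chi'(\tilde x)\rho^2\lesssim\frac1\Gamma\int\chi'(\tilde x)\ee_\nu+\frac1{L^2}.
\]
We now fix $\Gamma$ so large that this estimate and \eqref{pw} imply
\begin{equation}\label{pos}
\int\chi'(\tilde x)\St_\nu\ge\frac c2\int\chi'(\tilde x)\ee_\nu-\frac C{L^2}.
\end{equation}

\subsection{The time derivative}
At a maximum point we have $\partial_{x_0}F=0$, so that $\partial_tF=(\partial_t+\nu\partial_{x_0})F$. By the definition of $\nu$, the first variation of $F$ is that of $\int\chi(\tilde x)(p-\frac\nu2\rho)$ with $\nu$ held fixed. Thus \eqref{laws} and \eqref{flux} give
\[
\partial_tF=\frac1L\int\chi'(\tilde x)\St_\nu-\frac1{2L^3}\int\chi'''(\tilde x)\rho-\frac{L'}L\int\tilde x\chi'(\tilde x)\Big(p-\frac\nu2\rho\Big).
\]
The second term is $O(L^{-3})$. For the third one, recall that $L'=1/(2L)$ and that $\tilde x^2\chi'(\tilde x)$ is bounded. For every $\epsilon>0$ we have
\begin{gather*}
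L'\int|\tilde x|\chi'(\tilde x)|\psi||D_\nu\psi|\le\epsilon\int\chi'(\tilde x)\ee_\nu+C_\epsilon L^{-2},\\
L'|\tilde x|\chi'(\tilde x)\le\epsilon\chi'(\tilde x)+C_\epsilon L^{-4}.
\end{gather*}
We use the last inequality for the terms $n_\pm^2$ in \eqref{pw}. If $\epsilon$ is small, we find that the third term is bounded in absolute value by
\[
\frac c{2L}\int\chi'(\tilde x)\ee_\nu+C_uL^{-3}.
\]
Together with \eqref{pos}, this proves \eqref{goal}, and hence Theorem \ref{T3}. \qed

\end{document}
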